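\documentclass{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newcommand{\J}{\mathcal{J}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\lct}{\mathrm{lct}}

\begin{document}

\title{Stability thresholds on abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the stability threshold of a principally polarized abelian variety is at least $2$, with equality exactly when an elliptic curve splits off. For an arbitrary polarization, we determine the threshold up to a factor $e$, in every dimension, from the degrees of the abelian subvarieties. As a consequence we obtain a Moser-Trudinger inequality with the optimal uniform exponent, and positively curved Kähler-Einstein metrics with cone angles larger than $2\pi$.
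\end{abstract}

\maketitle

\section*{Introduction}

This article is concerned with the stability threshold $\delta(L)$ of an ample line bundle $L$ on a complex abelian variety $X$ of dimension $n\geq 1$. This invariant, introduced by Fujita and Odaka \cite{FO18}, is an averaged log canonical threshold. It has superseded Tian's $\alpha$-invariant \cite{Tia87} in the study of Kähler-Einstein metrics because it is exactly the optimal exponent in the Moser-Trudinger inequality, as Zhang proved for every polarization \cite{Zha24}.

On compactifications of reductive groups, Delcroix computed the equivariant $\alpha$-invariant from a polytope \cite{Del17}. There are polyhedral formulas for $\delta$ as well, on toric varieties \cite{BJ20} and on spherical Fano varieties \cite{Gol20}. All these computations reduce to invariant metrics or invariant valuations. Abelian varieties are the other building blocks of algebraic groups, and on them no such reduction is possible, since no nontrivial valuation is invariant under translations.

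We use the group in another way. Any two valuations can be tested on the same divisor, so we compare an almost optimal valuation with its images under translations and under the reflections $x\mapsto a-x$. This forces its center to be a translate of an abelian subvariety. Write $\chi(L)=L^n/n!$ and, for an abelian subvariety $B\neq X$, set
\[
c_B=\mathrm{codim}\,B,\qquad \chi_B=\frac{\chi(L)}{\chi(L|_B)},\qquad \mu(L)=\max_{B\neq X}\chi_B^{1/c_B}.
\]
The subvariety $B=0$ is allowed, with $\chi(L|_B)=1$. Our first result is the following.

\begin{thma}
Let $(X,L)$ be a polarized abelian variety. Then
\[
\min_{B\neq X}\left(\frac{2}{\chi_B}\right)^{1/c_B}\leq\delta(L)\leq\min_{B\neq X}\frac{c_B+1}{(c_B!\,\chi_B)^{1/c_B}}.
\]
In particular $1<\delta(L)\,\mu(L)<e$.
\end{thma}

For a principal polarization we have $\mu=1$, and we find the optimal lower bound together with its equality case. We say that $(X,\Theta)$ has an \emph{elliptic factor} if it is the product, as a principally polarized abelian variety, of an elliptic curve and a principally polarized abelian variety of dimension $n-1$.

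\begin{thmb}
Let $(X,\Theta)$ be a principally polarized abelian variety. Then
\[
\delta(\Theta)\geq 2,
\]
and equality holds if and only if $(X,\Theta)$ has an elliptic factor.
\end{thmb}

It follows that the minimum of $\delta$ over all polarizations of type $(a_1,\ldots,a_n)$ is $2/a_n$.

Theorem B is the counterpart for $\delta$ of the theorems of Kollár \cite[Theorem 17.13]{Kol95} and of Ein and Lazarsfeld \cite{EL97} on singularities of theta divisors, which give $\alpha(\Theta)=1$. Through the comparison of $\alpha$ and $\delta$ in \cite{BJ20}, those theorems yield $\delta(\Theta)\geq 1+\frac1n$. To our knowledge this was the best general bound.

Two ideas in our proofs come from earlier work. The use of a basis adapted to two valuations is due to Abban and Zhuang \cite{AZ22}. Zhuang \cite{Zhu21} applied it to intersect and to separate optimal centers on Fano varieties, and Section~\ref{sec:crit} adapts his strategy. The evenness of theta functions of order two was played against vanishing theorems by Mustaţă and Popa \cite[Section 29]{MP19}. More recently Meng and Popa \cite{MP26}, and independently Huang and Jiang, proved a theorem which implies our Proposition~\ref{sym} for indecomposable polarizations. We give a direct proof that covers all cases. Log canonical centers have also been compared with abelian subvarieties in the study of syzygies, see for instance \cite{Ito20}.

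The motivation for these estimates is the existence of Kähler-Einstein metrics. Let $\Delta$ be an effective real divisor in the class $\gamma\Theta$. We show that for $0<\gamma<2$ there is a solution of
\[
\mathrm{Ric}(\omega)=\gamma\omega-[\Delta].
\]
In dimension one this is Troyanov's theorem on spherical metrics on tori \cite{Tro91}. At $\gamma=2$, Lin and Wang showed that solvability on an elliptic curve depends on the lattice \cite{LW10}. In contrast, the equation is always solvable at $\gamma=2$, and slightly beyond, when there is no elliptic factor. We do not obtain a closed formula for $\delta(L)$ in general, and the metrics we construct are singular along $\Delta$.

\section{Valuations and multiplier ideals}

Throughout the article $(X,L)$ is a polarized complex abelian variety of dimension $n$. Subvarieties are irreducible and reduced, their degrees are computed with $L$, and $\equiv$ denotes numerical equivalence.

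\subsection{The stability threshold}

By a \emph{valuation} we mean a positive multiple of $\ord_E$, where $E$ is a prime divisor on a smooth birational model $\pi:X'\rightarrow X$. Its \emph{center} is $\pi(E)$. Its log discrepancy and expected vanishing order are defined by
\[
A(\ord_E)=1+\ord_E(K_{X'/X}),\qquad S(\ord_E)=\frac{1}{L^n}\int_0^{\infty}\vol(\pi^*L-tE)\,dt,
\]
and by homogeneity.

\begin{defn}
The \emph{stability threshold} of $L$ is $\delta=\delta(L)=\inf_v A(v)/S(v)$.
\end{defn}

We will use the following facts from \cite[Theorems A and C, Section 3]{BJ20}. We have $0<\delta<\infty$, and there is $\alpha>0$ such that
\begin{equation}\label{alpha}
v(D)\leq A(v)/\alpha
\end{equation}
for all valuations $v$ and all effective $\mathbb{Q}$-divisors $D\equiv L$. Let $S_m(v)$ be the maximum, over all bases $(s_i)$ of $H^0(X,L^m)$, of the average of the numbers $v(s_i)/m$. It is attained by any basis adapted to the filtration defined by $v$. Then $S_m(v)$ converges to $S(v)$. Moreover, given $\eta>0$, the inequality $S_m\leq(1+\eta)S$ holds on all valuations at once for $m$ large.

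Two filtrations of a finite dimensional vector space always have a common adapted basis, see \cite[Lemma 3.1]{AZ22}. Averaging the divisors of such a basis of $H^0(X,L^m)$, for $m$ large, gives the next statement.

\begin{lem}\label{two}
Let $v_1,v_2$ be valuations and $\eta>0$. There is an effective $\mathbb{Q}$-divisor $D\equiv L$ such that $v_i(D)\geq(1-\eta)S(v_i)$ for $i=1,2$, and $w(D)\leq(1+\eta)S(w)$ for every valuation $w$.
\end{lem}

\subsection{Multiplier ideals}\label{sec:mult}

Let $D$ be an effective $\mathbb{Q}$-divisor, $\mathfrak{a}$ a nonzero ideal sheaf and $\lambda\geq0$. The multiplier ideal $\J(D\cdot\mathfrak{a}^{\lambda})$ consists of the local functions $f$ such that
\[
v(f)>v(D)+\lambda v(\mathfrak{a})-A(v)
\]
for all valuations $v$. It is enough to test the divisors of a log resolution. We refer to \cite[Chapter 9]{Laz04} for its basic properties, and record those we need.

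\begin{itemize}
\item (Nadel vanishing.) If $\mathfrak{a}\otimes L^q$ is globally generated and $H$ is a line bundle with $H-D-\lambda qL$ ample, then $H\otimes\J(D\cdot\mathfrak{a}^{\lambda})$ has no higher cohomology.
\item Multiplier ideals commute with étale pullback, and with restriction to a general fiber of a smooth morphism.
\item If $\lambda\,\mult_y(\mathfrak{a})<1$, then $\J(\mathfrak{a}^{\lambda})$ is trivial at $y$. Consequently $v(f)\leq A(v)\,\mult_y(f)$ whenever $y$ lies in the center of $v$.
\item (Summation formula \cite{Tak06,JM08}.) We have
\[
\J(D\cdot(\mathfrak{a}+\mathfrak{b})^{\lambda})=\sum_{\lambda_1+\lambda_2=\lambda}\J(D\cdot\mathfrak{a}^{\lambda_1}\mathfrak{b}^{\lambda_2}).
\]
\item (de Fernex, Ein and Mustaţă \cite[Theorem 1.1]{dFEM04}.) An ideal $\mathfrak{a}$ with an isolated zero at a smooth point of a variety of dimension $c$ has colength at least $c^c/(c!\,\lct(\mathfrak{a})^c)$ at that point.
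\end{itemize}

\subsection{Abelian varieties}\label{sec:ab}

A \emph{reflection} is a map $\iota:x\mapsto a-x$, and a \emph{coset} is a translate of an abelian subvariety. Translations and reflections preserve the numerical class of $L$, hence the functions $A$ and $S$. We write $v^{\iota}$ for the valuation defined by $v^{\iota}(f)=v(\iota^*f)$.

We will need four classical facts. For the first three see \cite[Chapters 4, 5 and 12]{BL04}, and for the last one see \cite{Muk81}.

\begin{itemize}
\item There are finitely many abelian subvarieties of bounded degree.
\item If $\Theta$ is a symmetric theta divisor of a principal polarization, then every divisor in $|2\Theta|$ is symmetric.
\item For a principal polarization, every abelian subvariety $B$ has a complementary abelian subvariety $B'$, and
\[
\chi(\Theta|_B)=\chi(\Theta|_{B'}),\qquad \#(B\cap B')=\chi(\Theta|_B)^2.
\]
If these numbers equal $1$, then $(X,\Theta)$ is the polarized product of $B$ and $B'$.
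\item A coherent sheaf $\mathcal{Q}$ with $H^i(X,\mathcal{Q}\otimes P)=0$ for all $i\geq0$ and all $P\in\mathrm{Pic}^0(X)$ is zero.
\end{itemize}

\section{Critical subvarieties}\label{sec:crit}

In this section we show that $\delta$ is approached by valuations centered on a fixed abelian subvariety. Being the center of an almost optimal valuation is too weak a condition by itself, because a small perturbation of a valuation can shrink its center arbitrarily. We therefore add a quantitative requirement.

\subsection{Definition and existence}

For $0\leq k\leq n$, let $\delta_k$ be the infimum of $A/S$ over the valuations whose center has dimension at least $k$. Thus $\delta_0=\delta$ and $\delta_n=+\infty$. From now on, $d$ denotes the integer such that
\[
\delta=\delta_d<\delta_{d+1}.
\]

\begin{defn}
Let $R\geq1$ and $\eta>0$. A subvariety $Z\neq X$ is \emph{$(R,\eta)$-critical} if $\deg Z\leq R$ and if it is the center of a valuation $v$ such that
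\[
A(v)=1,\qquad v(I_Z)\geq 1/R,\qquad \delta S(v)\geq1-\eta.
\]
\end{defn}

This notion is preserved by translations and reflections.

\begin{lem}\label{exist}
There is $R$ such that, for every $\eta>0$, there is an $(R,\eta)$-critical subvariety of dimension $d$.
\end{lem}

\begin{proof}
Fix a rational number $t$ with $\delta<t<\delta_{d+1}$, and set $\kappa=\frac12(t/\delta-1)$. We may assume $\eta$ so small that
\[
t(1+\eta)<\delta_{d+1}\quad\text{and}\quad (1-\eta)^2\,t/\delta\geq1+\kappa.
\]
Choose $v$ with $A(v)=1$ and $\delta S(v)\geq1-\eta$, whose center $Z$ has dimension at least $d$. Let $D$ be given by Lemma~\ref{two} for $v_1=v_2=v$, and set $J=\J(tD)$.

A valuation $w$ whose center has dimension greater than $d$ satisfies $w(tD)<A(w)$, so the zero locus of $J$ has dimension at most $d$. On the other hand $v(J)>v(tD)-1\geq\kappa$. Hence $Z$ has dimension $d$ and is an irreducible component of this zero locus.

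Since $L^3$ is very ample, Nadel vanishing and Castelnuovo-Mumford regularity show that $J\otimes L^q$ is globally generated for $q=\lceil t\rceil+3n+1$. Let $\ell$ be the colength of $J$ at the generic point of $Z$. Intersecting $n-d$ general sections of $J\otimes L^q$, we get
\[
\ell\,\deg Z\leq q^{n-d}L^n.
\]
Moreover $I_Z^{\ell}\subset J$ at the generic point of $Z$, so $v(I_Z)\geq\kappa/\ell$. These bounds do not depend on $\eta$.
\end{proof}

\subsection{Intersections}

We first construct a single boundary which is almost singular along two given critical subvarieties.

\begin{lem}\label{boundary}
Let $R\geq1$ and $0<\varepsilon<1$. There is $\eta>0$ with the following property. If $Z_1$ and $Z_2$ are $(R,\eta)$-critical, then there is an effective $\mathbb{Q}$-divisor $\Delta\equiv tL$, with $t<\delta$, such that
\begin{enumerate}
\item $w(\Delta)\leq(1-\frac{\varepsilon}{4R})\,\delta S(w)\leq(1-\frac{\varepsilon}{4R})A(w)$ for every valuation $w$;
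\item $\J(\Delta\cdot I_{Z_i}^{\varepsilon})\subset I_{Z_i}$ for $i=1,2$.
\end{enumerate}
\end{lem}

\begin{proof}
Set $\theta=\varepsilon/R$. Choose a rational $t$ with $1-\theta<t/\delta<1-\theta/4$, and then $\eta$ such that
\[
(1+\eta)\,t/\delta\leq1-\theta/4\quad\text{and}\quad(1-\eta)^2\,t/\delta\geq1-\theta.
\]
Let $v_i$ be a valuation showing that $Z_i$ is critical. Let $D$ be given by Lemma~\ref{two}, and set $\Delta=tD$. The first property is clear. For the second, we have
\[
v_i(\Delta)+\varepsilon v_i(I_{Z_i})\geq1=A(v_i).
\]
So $v_i$ is positive on $\J(\Delta\cdot I_{Z_i}^{\varepsilon})$, which means that this ideal vanishes on $Z_i$.
\end{proof}

\begin{lem}\label{inter}
For every $R$ there is $R'$ with the following property. Given $\eta'>0$, there is $\eta>0$ such that, for any two $(R,\eta)$-critical subvarieties, their scheme-theoretic intersection is reduced and its irreducible components are $(R',\eta')$-critical.
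\end{lem}

\begin{proof}
Call the two subvarieties $Z_1$ and $Z_2$, and set $I=I_{Z_1}+I_{Z_2}$. Subvarieties of degree at most $R$ form a bounded family. Hence there is an integer $N$, depending only on $R$, such that
\begin{itemize}
\item $(\sqrt{I})^N\subset I$;
\item the components of $Z_1\cap Z_2$ have degree at most $N$;
\item $w(I)\leq NA(w)$ for every valuation $w$.
\end{itemize}
The last point follows from \eqref{alpha}, since a bounded twist of $I$ is globally generated.

Choose $\varepsilon>0$ with $2\varepsilon N\leq\min(1,\eta')$, and take $\eta$ and $\Delta$ from Lemma~\ref{boundary}. In the summation formula for $\J(\Delta\cdot I^{2\varepsilon})$, one of the two exponents in each term is at least $\varepsilon$. Therefore
\[
\J(\Delta\cdot I^{2\varepsilon})\subset I.
\]
If $f\in\sqrt{I}$, then for every $w$ we have $w(f)\geq w(I)/N\geq2\varepsilon w(I)$, and also $w(\Delta)<A(w)$. Thus $f\in\J(\Delta\cdot I^{2\varepsilon})$, and $I$ is radical.

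Let $Z$ be a component of $Z_1\cap Z_2$. The ideal $\J(\Delta\cdot I^{2\varepsilon})$ is nontrivial at the generic point of $Z$. So there is a valuation $w$, with $A(w)=1$ and with center containing $Z$, such that
\[
w(\Delta)+2\varepsilon w(I)\geq1.
\]
The first property of $\Delta$ gives $w(I)\geq\frac{1}{8R}$. In particular the center of $w$ lies in $Z_1\cap Z_2$, so it equals $Z$. Since $I$ is radical, $w(I_Z)=w(I)$. Finally,
\[
\delta S(w)\geq w(\Delta)\geq1-2\varepsilon N\geq1-\eta'.
\]
We can thus take $R'=\max(8R,N)$.
\end{proof}

\subsection{Critical subvarieties are cosets}

The reflection through a smooth point of a subvariety produces a second subvariety tangent to the first. The previous lemma makes such a tangency very restrictive.

\begin{prop}\label{coset}
For every $R$ there is $\eta>0$ such that every $(R,\eta)$-critical subvariety is a coset.
\end{prop}

\begin{proof}
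We prove the statement for subvarieties of dimension at most $k$, for all $R$, by induction on $k$. It is trivial for $k=0$. Given $R$, take $R'$ from Lemma~\ref{inter}, then $\eta'$ from the induction hypothesis applied to $R'$, and then $\eta$ from Lemma~\ref{inter}. Let $Z$ be $(R,\eta)$-critical of dimension $k$.

Suppose first that $2p-Z=Z$ for all $p\in Z$. Then $Z$ is stable under the translations by $2(p-p')$ for $p,p'\in Z$. Its stabilizer has dimension at least $k$, so $Z$ is a coset.

Otherwise, choose a very general smooth point $p\in Z$. Then $Z'=2p-Z$ differs from $Z$. Since there are only countably many abelian subvarieties $B$, we may also assume that $p+B\subset Z$ implies $Z+B=Z$.

The subvariety $Z'$ is $(R,\eta)$-critical. By Lemma~\ref{inter} and induction, $Z\cap Z'$ is a reduced union of cosets. Let $p+B_1,\ldots,p+B_j$ be its components through $p$. In exponential coordinates at $p$, the intersection is a reduced union of linear subspaces, so its Zariski tangent space is the sum of the Lie algebras of the $B_i$. This tangent space is also
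\[
T_pZ\cap T_pZ'=T_pZ.
\]
Hence $B_1+\cdots+B_j$ has dimension $k$. It stabilizes $Z$ by the choice of $p$, so $Z$ is a coset.
\end{proof}

We combine this with Lemma~\ref{exist}. There are only finitely many abelian subvarieties of degree at most $R$, so one of them serves for all $\eta$.

\begin{thm}\label{structure}
There are an abelian subvariety $B\neq X$ of dimension $d$ and a number $R$ such that $B$ is $(R,\eta)$-critical for every $\eta>0$.
\end{thm}

\section{Arbitrary polarizations}

In this section we prove Theorem A.

\subsection{The upper bound}

\begin{prop}\label{upper}
For every abelian subvariety $B$ of codimension $c\geq1$,
\[
\delta\leq\frac{c+1}{(c!\,\chi_B)^{1/c}}.
\]
\end{prop}

\begin{proof}
The normal bundle of $B$ is trivial, so
\[
h^0(X,L^m\otimes I_B^j)\geq m^n\chi(L)-\binom{j+c-1}{c}m^{n-c}\chi(L|_B).
\]
If $E$ is the exceptional divisor of the blow-up $\pi$ of $B$, this gives
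\[
\frac{\vol(\pi^*L-tE)}{L^n}\geq1-\frac{t^c}{c!\,\chi_B}.
\]
Integrating, we get $S(\ord_E)\geq\frac{c}{c+1}(c!\,\chi_B)^{1/c}$, while $A(\ord_E)=c$.
\end{proof}

\subsection{The lower bound}

\begin{prop}\label{lower}
Let $B$ be as in Theorem~\ref{structure}, and let $c$ be its codimension. Then $\delta^c\chi_B\geq2$.
\end{prop}

\begin{proof}
Let $Z_1$ and $Z_2$ be two distinct translates of $B$, and let $I$ be the ideal of their union. Choose $q$ such that $I\otimes L^q$ is globally generated. Let $\tau>\delta$ be rational, and write $\tau=a/k^2$ with positive integers $a$ and $k$. Choose $0<\varepsilon<1$ with $\delta+q\varepsilon<\tau$, and take $\Delta$ from Lemma~\ref{boundary}.

We claim that $\J(\Delta\cdot I^{\varepsilon})=I$. It is contained in $I$ by the second property of $\Delta$. It contains $I$ because $w(\Delta)<A(w)$ for all $w$ and $\varepsilon<1$.

Now pull back by the multiplication $k_X$ by $k$. This map is étale and $k_X^*L\equiv k^2L$. Nadel vanishing gives $H^1(X,L^a\otimes k_X^*I)=0$, so every section of $L^a$ over $k_X^{-1}(Z_1\cup Z_2)$ extends to $X$. This preimage is a disjoint union of $2k^{2c}$ translates of $B$. Counting sections,
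\[
a^n\chi(L)\geq2k^{2c}a^{n-c}\chi(L|_B),
\]
that is, $\tau^c\chi_B\geq2$. We conclude by letting $\tau$ tend to $\delta$.
\end{proof}

The two propositions give the two inequalities of Theorem A. Its last assertion follows since
\[
\frac{(c+1)^c}{c!}=\prod_{j=1}^c\Big(1+\frac1j\Big)^j<e^c.
\]

\section{Principal polarizations}

In this section $L=\OO(\Theta)$ is principal, and we prove Theorem B. The constant $2$ comes from the fact that $|2\Theta|$ does not separate a point from its opposite.

\subsection{Symmetric divisors}

\begin{prop}\label{sym}
Let $\iota$ be a reflection, and let $D\equiv t\Theta$ be an $\iota$-invariant effective $\mathbb{Q}$-divisor with $t<2$. Then every irreducible component $Z$ of the zero locus of $\J(D)$ satisfies $\iota(Z)=Z$.
\end{prop}

\begin{proof}
After a translation we may assume that $\iota(x)=-x$, and we choose $\Theta$ symmetric. Suppose that $\iota(Z)\neq Z$. We multiply $D$ by its log canonical threshold at the generic point of $Z$, which is at most $1$. The hypotheses still hold, and $(X,D)$ is now log canonical at that point. Set $J=\J(D)$. This ideal vanishes on $Z$ and on $\iota(Z)$.

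We construct a second multiplier ideal which differs from $J$ only along $Z$. Take a log resolution of $D$, and let $E_i$ be the exceptional divisors and the components of the pullback of $D$. Then $J$ is defined by the conditions
\begin{equation}\label{cond}
\ord_{E_i}(f)>\ord_{E_i}(D)-A(\ord_{E_i}).
\end{equation}
Let $\mathfrak{a}$ be the ideal of the union of those centers of the $E_i$ which do not contain $Z$. For $0<\varepsilon\ll\varepsilon'\ll1$, set
\[
J'=\J\big((1-\varepsilon)D\cdot\mathfrak{a}^{\varepsilon'}\big).
\]
Then $J'\supset\J(D\cdot\mathfrak{a}^{\varepsilon'})=J$. Moreover $J'$ is trivial at the generic point of $Z$, so $J'\neq J$.

Let $f\in J'$, and let us examine condition \eqref{cond}.
\begin{itemize}
\item If the center of $E_i$ does not contain $Z$, the condition holds, because $\varepsilon'\ord_{E_i}(\mathfrak{a})\geq\varepsilon\,\ord_{E_i}(D)$.
\item If the center strictly contains $Z$, the right hand side is negative, because $Z$ is a component of the zero locus of $J$.
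\item If the center is $Z$, the right hand side is at most $0$, so the condition holds as soon as $f$ vanishes on $Z$.
\end{itemize}
Therefore $J'\cap I_Z=J$, and $J'=J$ outside $Z$. In particular $J'$ vanishes on $\iota(Z)$.

A section of $J'(2\Theta)$ thus vanishes on $\iota(Z)$. Its divisor is symmetric, so it also vanishes on $Z$, and it is a section of $J(2\Theta)$. This shows that
\[
H^0(X,J'(2\Theta))=H^0(X,J(2\Theta)).
\]
Since $t<2$ and $\varepsilon'$ is small, Nadel vanishing applies to $J(2\Theta)\otimes P$ and to $J'(2\Theta)\otimes P$ for every $P\in\mathrm{Pic}^0(X)$. So the sheaf $\mathcal{Q}=(J'/J)(2\Theta)$ has Euler characteristic zero, and no twist $\mathcal{Q}\otimes P$ has higher cohomology. All the cohomology groups of all these twists then vanish. By Section~\ref{sec:ab} we get $\mathcal{Q}=0$, a contradiction.
\end{proof}

\subsection{The inequality}

\begin{prop}\label{ineq}
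We have $\delta(\Theta)\geq2$.
\end{prop}

\begin{proof}
Otherwise, choose a rational $t$ with $\delta<t<\min(2,\delta_{d+1})$. There is a valuation $v$ with $A(v)<tS(v)$ whose center $Z$ has dimension $d$. Reflections generate all translations, so some reflection $\iota$ satisfies $\iota(Z)\neq Z$.

Apply Lemma~\ref{two} to $v$ and $v^{\iota}$, and replace the resulting divisor $D$ by $\frac12(D+\iota^*D)$. This divisor is $\iota$-invariant and satisfies the same inequalities. For $\eta$ small enough we have $v(tD)>A(v)$, while $w(tD)<A(w)$ for every $w$ whose center has dimension greater than $d$. So $Z$ is a component of the zero locus of $\J(tD)$. This contradicts Proposition~\ref{sym}.
\end{proof}

\subsection{The equality case}

If there is an elliptic factor, its complement $B$ has $c_B=\chi_B=1$, so $\delta\leq2$ by Proposition~\ref{upper}.

For the converse we assume from now on that $\delta=2$, and we let $B$ be as in Theorem~\ref{structure}, of codimension $c=n-d$. We first show that the argument of Proposition~\ref{ineq} leaves no room: no divisor can vanish more than an average divisor along both $v$ and $v^{\iota}$ combined.

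\begin{lem}\label{nogain}
For every $\varepsilon>0$ there is a valuation $v$ with center $B$, with $A(v)=1$ and $2S(v)>1-\varepsilon$, such that
\[
v(D')+v^{\iota}(D')\leq1+\varepsilon
\]
for every effective $\mathbb{Q}$-divisor $D'\equiv\Theta$ and every reflection $\iota$ with $\iota(B)\neq B$.
\end{lem}

\begin{proof}
Since $\delta_{d+1}>2$, we can choose a rational $\sigma\in(0,1)$, and then $\eta\in(0,\varepsilon)$, such that
\[
\frac{2(1+\eta)}{\delta_{d+1}}+\frac{2\sigma}{\alpha}<1
\qquad\text{and}\qquad
(1-\sigma)(1-\eta)^2+\sigma(1+\varepsilon)>1.
\]
Let $v$ be a valuation showing that $B$ is $(R,\eta)$-critical. Suppose that the inequality of the lemma fails for some $D'$ and $\iota$. Take $D$ from Lemma~\ref{two} for $v$ and $v^{\iota}$, and set
\[
\Gamma=(1-\sigma)(D+\iota^*D)+\sigma(D'+\iota^*D').
\]
This divisor is $\iota$-invariant, and $\Gamma\equiv2\Theta$.

By the second condition on $\sigma$ and $\eta$, we have $v(\Gamma)>1=A(v)$. By the first condition and \eqref{alpha}, we have $w(\Gamma)<A(w)$ whenever the center of $w$ has dimension greater than $d$. So for rational $\lambda<1$ close to $1$, the subvariety $B$ is a component of the zero locus of $\J(\lambda\Gamma)$. This contradicts Proposition~\ref{sym}.
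\end{proof}

As a result, sections which are not very singular at a point outside $B$ are, for the most part, very singular along $B$.

\begin{lem}\label{isolated}
For every integer $q\geq3$, there are an integer $m$ and an ideal $\mathfrak{b}$, generated by sections of $\OO(m\Theta)$, such that $J=\J(\mathfrak{b}^{q/m})$ is trivial outside $B$ and
\[
\lct_p(J)\leq\frac{1}{q-2}\qquad\text{for all }p\in B.
\]
\end{lem}

\begin{proof}
Set $\rho=\frac{1}{2q}$. Choose $\varepsilon>0$ with $2\varepsilon/\rho<\rho^n/n!$, and take $v$ from Lemma~\ref{nogain}.

Fix $y\notin B$ and let $\iota(x)=y-x$. The center of $v^{\iota}$ is $B+y$, which contains $y$ and differs from $B$. For $m$ large, let $(s_i)$ be a basis of $H^0(X,\OO(m\Theta))$ adapted to both $v$ and $v^{\iota}$. It has $m^n$ elements. The numbers
\[
(1+\varepsilon)m-v(s_i)-v^{\iota}(s_i)
\]
are non-negative by Lemma~\ref{nogain}. Their average is at most $2\varepsilon m$, because $2S(v)>1-\varepsilon$. Hence the proportion of them exceeding $\rho m$ is at most $2\varepsilon/\rho$.

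On the other hand, $3\Theta$ is very ample and $\rho\leq\frac16$, so $|m\Theta|$ separates jets of order less than $\rho m$ at $y$. The sections with multiplicity at least $\rho m$ at $y$ therefore form a subspace of codimension at least $(\rho m)^n/n!$. So a proportion at least $\rho^n/n!$ of the $s_i$ have multiplicity less than $\rho m$ at $y$.

By the choice of $\varepsilon$, some $s=s_i$ satisfies both
\[
\mult_y(s)<\rho m\qquad\text{and}\qquad v(s)+v^{\iota}(s)\geq(1-\rho)m.
\]
Since $v^{\iota}(s)\leq\mult_y(s)$, we get $v(s)\geq(1-2\rho)m$.

The condition $\mult_z(s)<\rho m$ is Zariski open in $z$, so finitely many such sections suffice for all the points of $X\setminus B$. Taking powers, we may assume that they have the same degree $m$. The ideal $\mathfrak{b}$ which they generate satisfies
\[
v(\mathfrak{b})\geq(1-2\rho)m,\qquad\mult_z(\mathfrak{b})<\rho m\quad\text{for all }z\notin B.
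\]
As $q\rho<1$, the ideal $J$ is trivial outside $B$. Finally $v(J)>q(1-2\rho)-1=q-2$. Since $v$ has center $B$ and $A(v)=1$, this bounds $\lct_p(J)$ at every $p\in B$.
\end{proof}

We can now conclude by counting sections in the directions transverse to $B$.

\begin{proof}[End of the proof of Theorem B]
Let $B'$ be the complement of $B$. It has dimension $c$. Set $b=\chi(\Theta|_B)=\chi(\Theta|_{B'})$.

Fix $q\geq3$, take $\mathfrak{b}$ and $J$ from Lemma~\ref{isolated}, and let $Y$ be a general translate of $B'$. Then $J_Y=J\cdot\OO_Y$ is the multiplier ideal of $(\mathfrak{b}|_Y)^{q/m}$. Its zero locus consists of the $b^2$ points of $Y\cap B$.

Log canonical thresholds do not increase under restriction to a smooth subvariety, so that of $J_Y$ is at most $1/(q-2)$ at each of these points. By the inequality of de Fernex, Ein and Mustaţă, the colength of $J_Y$ at each of them is at least $c^c(q-2)^c/c!$.

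Nadel vanishing on $Y$ shows that $H^0(Y,\OO((q+1)\Theta))$ surjects onto the sections of $\OO_Y/J_Y$. Therefore
\[
(q+1)^c\,b\geq b^2\,\frac{c^c}{c!}\,(q-2)^c.
\]
Letting $q$ tend to infinity, we get $b\,c^c\leq c!$. This forces $c=1$ and $b=1$. So $B'$ is an elliptic curve, and $(X,\Theta)$ is the polarized product of $B$ and $B'$.
\end{proof}

\subsection{Other types}

\begin{cor}
If $L$ has type $(a_1,\ldots,a_n)$, with $a_1\mid\cdots\mid a_n$, then $\delta(L)\geq2/a_n$. Equality holds for a product of elliptic curves with these degrees.
\end{cor}

\begin{proof}
Let $(\lambda_i,\lambda_i')$ be a symplectic basis of the lattice of $X$, with pairings $a_i$. The sublattice spanned by the $(a_n/a_i)\lambda_i$ and the $\lambda_i'$ defines an isogeny $f:\widetilde X\rightarrow X$ such that $f^*L\equiv a_n\Theta$, with $\Theta$ principal.

Let $E$ be a divisor over $X$, and let $\widetilde E$ be a component of its preimage under the étale base change $f$. These divisors have the same log discrepancy. Omitting the pullbacks to birational models, we have
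\[
\vol(f^*L-t\widetilde E)\geq\vol(f^*(L-tE))=\deg f\cdot\vol(L-tE).
\]
Hence $S(\ord_{\widetilde E})\geq S(\ord_E)$, and $\delta(L)\geq\delta(a_n\Theta)\geq2/a_n$.

For the product, apply Proposition~\ref{upper} to the product $B$ of the first $n-1$ factors.
\end{proof}

\section{Kähler-Einstein metrics}

\subsection{The Moser-Trudinger inequality}

Let $\omega_0\in c_1(L)$ be the flat Kähler form. We normalize $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and Ricci forms so that they represent the first Chern class. The Monge-Ampère energy of a Kähler potential $\varphi$ is
\[
E(\varphi)=\frac{1}{(n+1)L^n}\sum_{j=0}^n\int_X\varphi\,(\omega_0+dd^c\varphi)^j\wedge\omega_0^{n-j}.
\]
By \cite[Theorem 2.2]{Zha24}, the threshold $\delta(L)$ is the supremum of the $\gamma>0$ such that
\begin{equation}\label{MT}
\sup_{\varphi}\int_Xe^{-\gamma(\varphi-E(\varphi))}\,\omega_0^n<\infty.
\end{equation}
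Theorem B thus takes the following analytic form.

\begin{cor}
On every principally polarized abelian variety, \eqref{MT} holds for all $0<\gamma<2$. It holds for some $\gamma>2$ if and only if there is no elliptic factor.
\end{cor}

\subsection{Cone angles larger than $2\pi$}

\begin{cor}
Let $\Delta=\sum\beta_i\Delta_i$ be an effective real divisor in the class $\gamma c_1(L)$, with $0<\gamma<\delta(L)$. There is a closed positive current $\omega\in c_1(L)$ with continuous potentials, which is a smooth Kähler metric outside $\Delta$, such that
\[
\mathrm{Ric}(\omega)=\gamma\omega-[\Delta].
\]
This applies whenever $\gamma\leq1/\mu(L)$. For a principal polarization it applies whenever $\gamma<2$, and also for $\gamma=2$ if there is no elliptic factor.
\end{cor}

The volume form of $\omega$ vanishes to order $2\beta_i$ along $\Delta_i$. In this weak sense the metric has cone angle $2\pi(1+\beta_i)$.

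\begin{proof}
This is the standard variational argument. Let $F=\prod|s_i|^{2\beta_i}$, where $s_i$ is a section defining $\Delta_i$, measured with a hermitian metric of translation invariant curvature. Then $F$ is bounded and $dd^c\log F=[\Delta]-\gamma\omega_0$. So it is enough to solve, for some constant $C>0$, the equation
\begin{equation}\label{MA}
(\omega_0+dd^c\varphi)^n=C\,F\,e^{-\gamma\varphi}\,\omega_0^n.
\end{equation}

Normalize potentials by $\sup\varphi=0$. Choose $\gamma'\in(\gamma,\delta(L))$, and $a\in(0,\gamma)$ small enough that the integrals $\int_Xe^{-a\varphi}\omega_0^n$ are uniformly bounded \cite{Tia87}. Write $\gamma=\sigma\gamma'+(1-\sigma)a$. Hölder's inequality and \eqref{MT} for the exponent $\gamma'$ give
\[
-E(\varphi)-\frac1\gamma\log\int_XFe^{-\gamma\varphi}\omega_0^n\geq\Big(1-\frac{\sigma\gamma'}{\gamma}\Big)(-E(\varphi))-C'.
\]
Since $\sigma\gamma'<\gamma$, the functional on the left is coercive. The inequality extends to potentials of finite energy by decreasing approximation.

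By \cite[Section 6]{BBGZ13}, see also \cite[Section 4]{BBEGZ19}, this functional has a minimizer of finite energy, and the minimizer solves \eqref{MA}. It has zero Lelong numbers, so the density in \eqref{MA} lies in $L^p$ for all finite $p$. The solution is therefore continuous by \cite{Kol98}, and smooth outside $\Delta$ by \cite[Appendix B]{BBEGZ19}.

The last assertions follow from Theorems A and B.
\end{proof}

\subsection{Examples}

\begin{exa}
If $X$ is simple, only $B=0$ occurs in Theorem A, which reads
\[
\left(\frac{2\,n!}{L^n}\right)^{1/n}\leq\delta(L)\leq\frac{n+1}{(L^n)^{1/n}}.
\]
\end{exa}

\begin{exa}
The two bounds of Theorem A agree on subvarieties of codimension one. So if the minimum on the left is attained by such a subvariety $B$, we get the exact value
\[
\delta(L)=\frac{2\,\chi(L|_B)}{\chi(L)}.
\]
\end{exa}

\begin{exa}
Let $X$ be the Jacobian of a smooth curve of genus $n\geq2$. Its theta divisor is irreducible, so there is no elliptic factor and
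\[
2<\delta(\Theta)\leq\frac{n+1}{(n!)^{1/n}}<e.
\]
In genus two this confines $\delta(\Theta)$ to the interval $(2,3/\sqrt2\,]$. Taking $\Delta=2\Theta$, we see that every such Jacobian carries a positively curved Kähler-Einstein metric with cone angle $6\pi$ along its theta divisor. In genus one, rectangular tori carry no such metric \cite{LW10}.
\end{exa}

\end{document}
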